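# Magnetohydrodynamics with guide field transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible magnetohydrodynamic equations on the torus of dimension $d=2,3$, in a spatially uniform guide field that fluctuates in time. The guide field is an energy-conserving transport noise that moves the two Elsässer variables in opposite directions. We prove that it prevents singularities in the ideal system. For fractional Brownian noise of any non-zero intensity and Hurst index $H<1/(d+4)$, almost surely every smooth datum has a global smooth solution. For $H<1/(d+6)$, every finite energy datum has exactly one weak solution, and this solution conserves energy and cross helicity. For Brownian noise in two dimensions, we prove global regularity whenever one of viscosity and resistivity is positive.

## 1. Introduction

### 1.1. Background

This paper concerns global regularity for the incompressible magnetohydrodynamic (MHD) equations with transport noise. We work on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\in\{2,3\}$. Without noise, the divergence-free velocity $u$ and magnetic field $b$ solve
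$$
\begin{aligned}
\partial_tu+u\cdot\nabla u-b\cdot\nabla b+\nabla p&=\nu\Delta u,\\
\partial_tb+u\cdot\nabla b-b\cdot\nabla u&=\eta\Delta b.
\end{aligned}\tag{1.1}
$$
In the ideal case $\nu=\eta=0$, the Elsässer variables $z^\pm:=u\pm b$ serve as Riemann invariants:
$$
\partial_tz^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=0. \tag{1.2}
$$

Global smooth solutions of (1.2) are known on the whole space for small perturbations of a constant magnetic field [BSS, CL, HXY]. For large data the system contains the Euler equations, for which singularities have been constructed in three dimensions from $C^{1,\alpha}$ data [El] and with smooth forcing [AB]. Weak solutions need not be unique or conserve energy [BBV, FLS].

In two dimensions, (1.1) is globally regular when both $\nu$ and $\eta$ are positive [ST]. When one of them vanishes there are results for small data [LXZ] and for stronger magnetic diffusion [CWY]. To our knowledge the large data problem is then open, as it is for (1.2).

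Whether transport noise can prevent singularities in fluid equations is a central question in regularisation by noise. The answer is positive for linear transport and induction equations [FGP, FMN, BT], and negative for the Burgers equation [ABT]. For nonlinear viscous models, a noise chosen according to the size of the data gives global solutions with high probability. This was shown in [FL, Ag] for Navier–Stokes, and in [Lu] for viscous and resistive MHD. For the three-dimensional Euler equations, blow-up can be delayed by a pseudo-transport noise [JR], or prevented by a superlinear Itô noise that does not conserve energy [BMX]. We know of no result giving global regularity for ideal MHD under a linear, energy-conserving noise.

Our starting point is Pang's study [Pa] of the variational wave equation. There, a gradient noise acts on the Riemann invariants through a matrix that is not a multiple of the identity. Such a noise is compatible with the energy estimate, but no change of frame removes it. MHD has a natural noise of this kind. Adding a uniform guide field $\dot w(t)$ to $b$ in the quadratic terms of (1.1) gives
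$$
\begin{aligned}
\mathrm du+(u\cdot\nabla u-b\cdot\nabla b+\nabla p)\,\mathrm dt&=\nu\Delta u\,\mathrm dt+\textstyle\sum_i\partial_ib\circ\mathrm dw^i,\\
\mathrm db+(u\cdot\nabla b-b\cdot\nabla u)\,\mathrm dt&=\eta\Delta b\,\mathrm dt+\textstyle\sum_i\partial_iu\circ\mathrm dw^i.
\end{aligned}\tag{1.3}
$$
In Elsässer variables the noise is $\pm\sum_i\partial_iz^\pm\circ\mathrm dw^i$.

For the ideal system we use the notion of irregularity introduced by Catellier and Gubinelli.

**Assumption 1.1.** The path $w:[0,\infty)\to\mathbb R^d$ is continuous. There are $\rho>0$ and $\gamma\in(\frac12,1)$ such that for every $T$ and some $\Lambda_T<\infty$,
$$
\Big|\int_s^te^{i\xi\cdot w_{t'}}\,\mathrm dt'\Big|\le\Lambda_T\,(t-s)^\gamma(1+|\xi|)^{-\rho},\qquad 0\le s\le t\le T,\quad \xi\in\mathbb R^d.
$$

By [CG, Theorem 1.4], for every $\rho<1/(2H)$ there is $\gamma>\frac12$ for which a $d$-dimensional fractional Brownian motion of Hurst index $H$ almost surely satisfies this assumption. So does any non-zero multiple of it.

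Our main theorems follow. All vector fields are divergence-free, and solutions are defined in Section 1.4.

**Theorem 1.2 (Global regularity).** *Let $\nu=\eta=0$, and let Assumption 1.1 hold with $\rho>\frac d2+2$. For every smooth $(u^0,b^0)$, (1.3) has a unique smooth solution on $[0,\infty)$. For every integer $m\ge1$ and $t\le T$,*
$$
\|(u,b)(t)\|_{H^m}\le C\,\|(u^0,b^0)\|_{H^m}\exp\Big(Ct\big(\Lambda_T\|(u^0,b^0)\|_{L^2}\big)^{1/\gamma}\Big), \tag{1.4}
$$
*where $C=C(d,m,\rho,\gamma)$.*

**Theorem 1.3 (Well-posedness in the energy space).** *Let $\nu=\eta=0$, and let Assumption 1.1 hold with $\rho>\frac d2+3$. For every $(u^0,b^0)\in L^2$, (1.3) has exactly one weak solution. It lies in $C([0,\infty);L^2)$ and conserves $\|u\|_{L^2}^2+\|b\|_{L^2}^2$ and $\int u\cdot b\,\mathrm dx$. The solution map is continuous from $L^2$ to $C([0,T];L^2)$, and (1.4) holds whenever the data lie in $H^m$.*

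For fractional Brownian noise these theorems apply when $H<1/(d+4)$ and $H<1/(d+6)$, respectively. The exceptional null set does not depend on the data.

Brownian motion is not irregular enough for Theorem 1.2. In two dimensions, however, it is enough for both partially dissipative systems.

**Theorem 1.4 (Brownian guide fields).** *Let $d=2$ and $w=\sigma W$, where $\sigma\neq0$ and $W$ is a planar Brownian motion. Let $\nu,\eta\ge0$ with $\nu+\eta>0$. For every $(u^0,b^0)\in L^2$, (1.3) has a unique global pathwise solution. Almost surely it is smooth in $x$ for all $t>0$. If the data lie in $H^m$, $m\in\mathbb N$, then it lies in $C([0,\infty);H^m)$.*

### 1.2. The guide field

The field $\dot w$ is prescribed externally, and (1.3) describes the fluctuations about it. That a large-scale magnetic field weakens the nonlinear interaction by separating $z^+$ from $z^-$ is a classical idea of Kraichnan [Kr]. It also underlies [BSS]. A constant field separates localised waves once and for all, which requires an unbounded domain. A rough field separates them at every small scale, including on the torus.

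We do not claim that our ranges of $H$ are optimal. An eddy of size $\ell$ and unit energy turns over in time $\ell^{1+d/2}$, while the noise moves it a distance $\ell$ in time $\ell^{1/H}$. This heuristic suggests the threshold $H=2/(d+2)$. The ideal system with Brownian noise is not settled here, and neither is the deterministic problem.

### 1.3. Strategy and outline of paper

In frames moving with the noise, each Elsässer variable is transported by a rapidly translated copy of the other. Time averages of this drift are smooth, with bounds depending only on the energy. Section 2 records this fact and two sewing lemmas.

Combining irregularity with a conservation law goes back to Chouk and Gubinelli [ChG], for semilinear dispersive equations. MHD is quasilinear, and averaging gains no derivatives on the transported field. We overcome this in Section 3 with a renormalisation and double commutator structure, loosely analogous to the one that [Pa] uses to prove uniqueness.

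The derivative of the $H^m$ energy is a commutator with the drift. To average it we need its own time increments, which involve a second commutator. Both are controlled by the renormalised equation for the products $\partial^\alpha z^\pm\cdot\partial^\beta z^\pm$. In that equation the pressure is of lower order.

Section 4 deduces Theorem 1.2. Section 5 applies the same linear estimate to a dual equation and proves Theorem 1.3.

Section 6 proves Theorem 1.4 by Galerkin approximation and a stochastic Gronwall argument, as in [Pa]. It is observed there that a viscosity acting only on the sum of the Riemann invariants does not control them separately. Here that is the case $\eta=0$, and the noise supplies the missing coercivity. This resembles the finite-dimensional stabilisation by noise in [ACW].

### 1.4. Definitions of solutions

Let $\mathbf P$ be the Leray projector, and let $\Pi_N$ project onto the frequencies $|k|\le N$. Set
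$$
Z^\pm(t,x):=z^\pm(t,x\mp w_t),\qquad \tau^\pm_tf:=f(\cdot\mp2w_t).
$$
For $\nu=\eta=0$, the chain rule turns (1.3) into
$$
\partial_tZ^\pm+\mathbf P\big((\tau^\pm_tZ^\mp)\cdot\nabla Z^\pm\big)=0. \tag{1.5}
$$
This makes sense for every continuous $w$, and we take it as the meaning of (1.3); see also Remark 4.1.

**Definition 1.5 (Ideal solutions).** A smooth solution is a pair $Z=(Z^+,Z^-)$, of class $C^1$ in time with values in $C^\infty$, that solves (1.5). A weak solution is a locally bounded measurable map $t\mapsto Z_t\in L^2$ such that, for every $t$ and every smooth divergence-free $\chi$,
$$
\langle Z^\pm_t,\chi\rangle=\langle Z_0^\pm,\chi\rangle+\int_0^t\big\langle Z^\pm_{t'},(\tau^\pm_{t'}Z^\mp_{t'})\cdot\nabla\chi\big\rangle\,\mathrm dt'.
$$
Weak solutions are weakly continuous in $L^2$. No energy inequality is assumed.

**Definition 1.6 (Pathwise solutions).** In the setting of Theorem 1.4, fix a stochastic basis carrying $W$. A pathwise solution is an adapted process with paths in $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$ that satisfies the Itô form (6.1) of (1.3) in $H^{-1}$.

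## 2. Averaging and sewing

### 2.1. Averaged translations

We normalise the measure on $\mathbb T^d$, write $\langle k\rangle:=1+|k|$, and set
$$
\|f\|_{H^a}^2:=\sum_k\langle k\rangle^{2a}|\hat f(k)|^2,\qquad |f|_a:=\sum_k\langle k\rangle^a|\hat f(k)|.
$$
Since $\langle k+l\rangle^a\le\langle k\rangle^{|a|}\langle l\rangle^a$, Young's convolution inequality gives
$$
\|\phi f\|_{H^a}\le|\phi|_{|a|}\|f\|_{H^a},\qquad a\in\mathbb R. \tag{2.1}
$$

Throughout Sections 2–5, $s\le r\le t$ are times in a compact interval $I\subset[0,T]$. We write $h:=t-s$ and $f_{s,t}:=f_t-f_s$. The symbol $\tau$ stands for either of $\tau^\pm$, and
$$
\mu_{s,t}:=\int_s^t\tau_{t'}\,\mathrm dt'.
$$

**Lemma 2.1.** *If $\rho>\frac d2+q$, then with $\lambda:=C(d,q,\rho)\Lambda_T$,*
$$
|\mu_{s,t}f|_{a+q}\le\lambda h^\gamma\|f\|_{H^a},\qquad a\in\mathbb R. \tag{2.2}
$$
*The bound persists if the same Fourier weight is inserted on both sides.*

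*Proof.* The operator $\mu_{s,t}$ is a Fourier multiplier bounded by $\Lambda_Th^\gamma\langle k\rangle^{-\rho}$. Apply the Cauchy–Schwarz inequality and $\sum_k\langle k\rangle^{2(q-\rho)}<\infty$. ∎

### 2.2. Sewing lemmas

Every increment that we estimate is a finite sum of terms of the form
$$
Y_{s,t}=\int_s^t\mathcal N_{t'}(\tau_{t'}B_{t'})\,\mathrm dt',
$$
with $\mathcal N_{t'}$ linear. Freezing everything except the translation gives the *germ* $\Xi_{s,t}:=\mathcal N_s(\mu_{s,t}B_s)$. Its defect of additivity is
$$
\delta\Xi_{s,r,t}:=\Xi_{s,t}-\Xi_{s,r}-\Xi_{r,t}=\mathcal N_s(\mu_{r,t}B_s)-\mathcal N_r(\mu_{r,t}B_r).
$$
Let $\|\cdot\|_{(0)}$ be a weighted $\ell^2$ or $\ell^\infty$ norm of Fourier coefficients. Let $\|\cdot\|_{(i)}$ be the same norm with the additional weight $\langle n\rangle^{-i}$. The first lemma is the sewing estimate of [Gu].

**Lemma 2.2.** *Suppose that for every $[s,t]$, the sums of $\Xi$ over its dyadic partitions converge to $Y_{s,t}$ coefficientwise. If $\|\delta\Xi_{s,r,t}\|_{(2)}\le Dh^\theta$ with $\theta>1$, then*
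$$
\|Y_{s,t}-\Xi_{s,t}\|_{(2)}\le C_\theta Dh^\theta.
$$

*Proof.* The sums at levels $j$ and $j+1$ differ by at most $2^jD(2^{-j}h)^\theta$. Sum over $j$ and use lower semicontinuity of the norm. ∎

*Remark 2.3.* For smooth solutions the convergence hypothesis follows from continuity in time. For weak solutions we first replace $B$ by $\Pi_RB$. Each coefficient of the integrand is then a finite sum of continuous functions, so the hypothesis holds. None of our bounds on $\delta\Xi$ increases under this truncation. Each coefficient is a pairing of bounded $L^2$ functions, so dominated convergence lets us send $R\to\infty$. Thus Lemma 2.2 applies to weak solutions too. It also applies to scalar $Y$.

The next lemma is a form of the interpolation argument for unbounded rough drivers [BG, DGHT]. Put $[Y]:=\sup_{s<t}h^{-\gamma}\|Y_{s,t}\|_{(1)}$.

**Lemma 2.4.** *In the setting above, suppose that $\sup_I\|Y\|_{(0)}\le M$, that $[Y]<\infty$, and that*
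$$
\|\Xi_{s,t}\|_{(1)}\le KMh^\gamma,\qquad\|\delta\Xi_{s,r,t}\|_{(2)}\le K\big([Y]+KM\big)h^{2\gamma}.
$$
*Then $[Y]\le C(\gamma)KM$.*

*Proof.* Splitting frequencies at $\langle n\rangle=R>0$ gives
$$
\|Y_{s,t}\|_{(1)}\le\frac{2M}R+\|\Xi_{s,t}\|_{(1)}+R\,\|Y_{s,t}-\Xi_{s,t}\|_{(2)}. \tag{2.3}
$$
Use Lemma 2.2 with $\theta=2\gamma$, and choose $R=(2C_\theta Kh^\gamma)^{-1}$. This yields $[Y]\le CKM+\frac12[Y]$. ∎

## 3. Commutator estimates for the linear equation

In this section we estimate smooth solutions of
$$
\partial_tf+\mathbf P(v\cdot\nabla f)=0,\qquad v_t=\tau_tB_t, \tag{3.1}
$$
using only time averages of the drift $v$.

Fix an integer $m\ge1$ and a parameter $\kappa\ge1$. With $\omega(k):=1+|k|/\kappa$, define
$$
\|f\|_a^2:=\sum_k\langle k\rangle^{2a}\omega(k)^{2m}|\hat f(k)|^2,\qquad |v|_{a,*}:=\sum_k\langle k\rangle^a\omega(k)^{m-1}|\hat v(k)|,
$$
$$
\mathcal E(f):=\|f\|_{L^2}^2+\kappa^{-2m}\|\nabla^mf\|_{L^2}^2.
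$$
Then $\mathcal E(f)\simeq\|f\|_0^2$. All constants in this section are independent of $\kappa$. This will let us make $\mathcal E$ comparable to the conserved energy.

Since $\omega(k+l)\le\omega(k)\omega(l)$ and $\omega(k)\le\langle k\rangle$, writing $v\cdot\nabla f=\operatorname{div}(v\otimes f)$ gives
$$
\|\mathbf P(v\cdot\nabla f)\|_{a-1}\le C|v|_{1+|a|,*}\|f\|_a. \tag{3.2}
$$

**Proposition 3.1.** *Let $B\in C(I;C^\infty)$, and let $f\in C^1(I;C^\infty)$ solve (3.1). Suppose that for all $s\le r\le t$ and $t'$ in $I$,*
$$
|\mu_{s,t}B_{t'}|_{2,*}\le Kh^\gamma,\qquad|\mu_{r,t}B_{s,r}|_{1,*}\le K^2h^{2\gamma}. \tag{3.3}
$$
*Set $M:=\sup_I\|f\|_0$. Then, with $C=C(d,m,\gamma)$,*

(i) $\|f_{s,t}\|_{-1}\le CKMh^\gamma$,

(ii) $|\mathcal E(f_t)-\mathcal E(f_s)|\le CKM^2h^\gamma$.

*Proof.*

*1. Temporal regularity of $f$.* Use the norms $\|\cdot\|_{(i)}=\|\cdot\|_{-i}$ and the germ $\Xi_{s,t}=-\mathbf P(\mu_{s,t}B_s\cdot\nabla f_s)$. Then
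$$
\delta\Xi_{s,r,t}=\mathbf P(\mu_{r,t}B_{s,r}\cdot\nabla f_r)+\mathbf P(\mu_{r,t}B_s\cdot\nabla f_{s,r}).
$$
By (3.2) with $a=0,-1$, and by (3.3),
$$
\|\Xi_{s,t}\|_{-1}\le CKMh^\gamma,\qquad\|\delta\Xi_{s,r,t}\|_{-2}\le CK\big(KM+[f]\big)h^{2\gamma}.
$$
Lemma 2.4 gives (i).

*2. The renormalised equation.* Since $v$ and $f$ are divergence-free, (3.1) reads
$$
\partial_tf+v\cdot\nabla f+\nabla p=0,\qquad p=p(v,f):=-\Delta^{-1}\operatorname{div}(f\cdot\nabla v).
$$
For multi-indices with $|\alpha|=|\beta|=m$, set
$$
Q_{\alpha\beta}:=\kappa^{-2m}\,\partial^\alpha f\cdot\partial^\beta f,\qquad F_\alpha(v,f):=\sum_{\alpha'\le\alpha,\ |\alpha'|\ge2}\binom\alpha{\alpha'}\partial^{\alpha'}v\cdot\nabla\partial^{\alpha-\alpha'}f.
$$
By the Leibniz rule, the array $Q=(Q_{\alpha\beta})$ satisfies
$$
\partial_tQ=\mathcal L(v,Q)+\mathcal R(v,f,f), \tag{3.4}
$$
where
$$
\begin{aligned}
\mathcal L_{\alpha\beta}(v,Q)&:=-\operatorname{div}(vQ_{\alpha\beta})-\sum_{i,j}\partial_iv_j\big(\alpha_iQ_{\alpha-e_i+e_j,\beta}+\beta_iQ_{\alpha,\beta-e_i+e_j}\big),\\
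\mathcal R_{\alpha\beta}(v,f,g)&:=-\kappa^{-2m}\Big[F_\alpha(v,f)\cdot\partial^\beta g+\operatorname{div}\big(\partial^\alpha p(v,f)\,\partial^\beta g\big)\Big]+(\alpha\leftrightarrow\beta).
\end{aligned}
$$
The pressure term is a divergence because the vector indices in $Q$ are contracted and $\operatorname{div}\partial^\beta f=0$.

*3. Bounds on $\mathcal L$ and $\mathcal R$.* From here on, $\|Q\|_{(i)}:=\sup_n\langle n\rangle^{-i}|\hat Q(n)|$. Thus $\|Q\|_{(0)}\le CM^2$. Since
$$
|\hat{\mathcal L}(n)|\le C\sum_k(|n|+|k|)\,|\hat v(k)|\,|\hat Q(n-k)|,
$$
we have
$$
\|\mathcal L(v,Q)\|_{(i+1)}\le C|v|_{i+1,*}\|Q\|_{(i)},\qquad i=0,1. \tag{3.5}
$$

For $\mathcal R$, using $\kappa^{-m}|j|^m\le\omega(j)^m$,
$$
|\hat{\mathcal R}(n)|\le C\sum_{k+l+j=n}\mathfrak m\,|\hat v(k)|\,|\hat f(l)|\,\omega(j)^m|\hat g(j)|,
$$
$$
\mathfrak m:=\kappa^{-m}\Big(|k|^2|l|(|k|+|l|)^{m-2}+|n||k|(|k|+|l|)^{m-1}\Big).
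$$
The first summand of $\mathfrak m$ is absent when $m=1$. Note that $\langle l\rangle/\kappa\le\omega(l)$. If $|l|\ge|k|$, then
$$
\mathfrak m\le C\kappa^{-m}\langle n\rangle\langle k\rangle^2|l|^{m-1}\le C\langle n\rangle\langle k\rangle^2\langle l\rangle^{-1}\omega(l)^m.
$$
If $|k|\ge|l|$, then
$$
\mathfrak m\le C\kappa^{-m}\langle n\rangle|k|^m\langle l\rangle\le C\langle n\rangle\langle k\rangle\,\omega(k)^{m-1}\omega(l).
$$
In both cases,
$$
\mathfrak m\le C\langle n\rangle\,\Theta\,\omega(k)^{m-1}\omega(l)^m,\qquad\Theta:=\frac{\langle k\rangle^2}{\langle k\rangle+\langle l\rangle}.
$$
Because $\langle j\rangle\le\langle n\rangle(\langle k\rangle+\langle l\rangle)$,
$$
\Theta\le\min\Big\{\langle k\rangle,\ \frac{\langle k\rangle^2}{\langle l\rangle},\ \frac{\langle n\rangle\langle k\rangle^2}{\langle j\rangle}\Big\}.
$$
The Cauchy–Schwarz inequality in $l$, for fixed $k$, now gives
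$$
\begin{aligned}
\|\mathcal R(v,f,g)\|_{(1)}&\le C|v|_{1,*}\|f\|_0\|g\|_0,\\
\|\mathcal R(v,f,g)\|_{(2)}&\le C|v|_{2,*}\min\big\{\|f\|_{-1}\|g\|_0,\ \|f\|_0\|g\|_{-1}\big\}.
\end{aligned}\tag{3.6}
$$

*4. Temporal regularity of $Q$.* The germ of (3.4) is
$$
\Xi_{s,t}=\mathcal L(\mu_{s,t}B_s,Q_s)+\mathcal R(\mu_{s,t}B_s,f_s,f_s),
$$
and $\|\Xi_{s,t}\|_{(1)}\le CKM^2h^\gamma$. Moreover,
$$
\begin{aligned}
-\delta\Xi_{s,r,t}={}&\mathcal L(\mu_{r,t}B_{s,r},Q_r)+\mathcal R(\mu_{r,t}B_{s,r},f_r,f_r)+\mathcal L(\mu_{r,t}B_s,Q_{s,r})\\
&+\mathcal R(\mu_{r,t}B_s,f_{s,r},f_r)+\mathcal R(\mu_{r,t}B_s,f_s,f_{s,r}).
\end{aligned}
$$
We bound these five terms in $\|\cdot\|_{(2)}$ using (3.3), (3.5) and (3.6). The first two are at most $CK^2M^2h^{2\gamma}$. The third is at most $CK[Q]h^{2\gamma}$. By (i), the last two are at most $CK^2M^2h^{2\gamma}$.

Lemma 2.4 gives $[Q]\le CKM^2$. Finally,
$$
\mathcal E(f)=\|f\|_{L^2}^2+\sum_{|\alpha|=m}\frac{m!}{\alpha!}\,\hat Q_{\alpha\alpha}(0),
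$$
and (3.1) conserves $\|f\|_{L^2}$. This proves (ii). ∎

## 4. Global smooth solutions

We now prove Theorem 1.2.

The translations $\tau_t^\pm$ preserve all Sobolev norms, commute with derivatives, and are continuous in $t$. The classical energy method for the Euler equations [MB, Chapter 3] therefore applies to (1.5), with the estimate
$$
\frac{\mathrm d}{\mathrm dt}\|Z\|_{H^m}\le C_m\|\nabla Z\|_{L^\infty}\|Z\|_{H^m}.
$$
It gives a unique maximal smooth solution, which continues as long as $\|Z\|_{H^3}$ is bounded. Both $\|Z^+\|_{L^2}$ and $\|Z^-\|_{L^2}$ are conserved.

It remains to prove (1.4) on the interval of existence. Let $E:=\|Z_0\|_{L^2}$, which we may assume positive. Take $q=2$ in Lemma 2.1.

*Step 1: The drift condition.* On an interval $I$ of existence, put
$$
M:=\sup_I\max_\pm\|Z^\pm\|_0,\qquad L:=\sup_{s<t}\max_\pm h^{-\gamma}\|Z^\pm_{s,t}\|_{-1}<\infty.
$$
By Lemma 2.1, $B=Z^\mp$ satisfies (3.3) with $K=\lambda M+\sqrt{\lambda L}$. Proposition 3.1(i), applied to $f=Z^\pm$, gives
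$$
L\le C\lambda M^2+CM\sqrt{\lambda L}.
$$
Hence $L\le C\lambda M^2$ and $K\le C\lambda M$. Writing $\mathcal E(Z):=\mathcal E(Z^+)+\mathcal E(Z^-)$, part (ii) yields
$$
|\mathcal E(Z_t)-\mathcal E(Z_s)|\le C_1\lambda|I|^\gamma\Big(\sup_I\mathcal E(Z)\Big)^{3/2}, \tag{4.1}
$$
with $C_1$ independent of $\kappa$.

*Step 2: The choice of $\kappa$.* Fix a time $t_0$ and set
$$
\kappa^m:=\max\big\{1,\ \|\nabla^mZ_{t_0}\|_{L^2}/E\big\},\qquad h_0:=(8C_1\lambda E)^{-1/\gamma}.
$$
Then $\mathcal E(Z_{t_0})\le2E^2$. Let $t\le\min\{t_0+h_0,T\}$. If $\mathcal E(Z)\le4E^2$ on $[t_0,t]$, then (4.1) improves this bound to $3E^2$. By continuity, the improved bound holds for all such $t$ in the interval of existence. Subtracting the conserved energy,
$$
\|\nabla^mZ_t\|_{L^2}^2\le2\kappa^{2m}E^2=2\max\big\{E^2,\ \|\nabla^mZ_{t_0}\|_{L^2}^2\big\}.
$$
The step $h_0$ does not depend on $t_0$, so iteration gives (1.4). The case $m=3$ shows that the solution is global. ∎

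*Remark 4.1.* Let smooth paths $w^N$ converge to $w$ uniformly on $[0,T]$. Let $Y$ be the difference of the corresponding solutions of (1.5) with the same smooth data. The classical estimate
$$
\frac{\mathrm d}{\mathrm dt}\|Y\|_{H^3}\le C\big(\|Z\|_{H^4}+\|Y\|_{H^3}\big)\|Y\|_{H^3}+C|w^N_t-w_t|\,\|Z\|_{H^4}^2
$$
shows that for large $N$ the solutions driven by $w^N$ exist on $[0,T]$, and that they converge to $Z$. Thus (1.5) is the Wong–Zakai interpretation of (1.3).

## 5. Existence and uniqueness of finite energy solutions

In this section $\rho>\frac d2+3$, and we take $q=3$ in Lemma 2.1. Lowering $\gamma$ only changes $\Lambda_T$, so we may assume $\frac12<\gamma\le\frac{11}{20}$.

### 5.1. Temporal regularity of weak solutions

We first show that every weak solution is regular enough in time for the averaging to act.

**Lemma 5.1.** *If $Z$ is a weak solution with $\sup_{[0,T]}\|Z\|_{L^2}\le M$, then*
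$$
\|Z_{s,t}\|_{H^{-1}}\le C\lambda M^2h^\gamma.
$$

*Proof.* The germ for $Z^+$ is $\Xi_{s,t}=-\mathbf P\operatorname{div}(\mu_{s,t}Z_s^-\otimes Z_s^+)$. By (2.1),
$$
\begin{aligned}
\|\Xi_{s,t}\|_{H^{-1}}&\le M|\mu_{s,t}Z_s^-|_0,\\
\|\delta\Xi_{s,r,t}\|_{H^{-2}}&\le M|\mu_{r,t}Z^-_{s,r}|_0+|\mu_{r,t}Z^-_s|_1\,\|Z^+_{s,r}\|_{H^{-1}}.
\end{aligned}\tag{5.1}
$$
The same holds with the signs exchanged. If we know that $[Z]:=\sup h^{-\gamma}\|Z_{s,t}\|_{H^{-1}}$ is finite, then (2.2) and Lemma 2.4, with $K=C\lambda M$, finish the proof.

To prove finiteness, let $h\le1$, and allow constants to depend on $M$ and $\Lambda_T$. The equation gives $|\hat Z_{s,t}(k)|\lesssim|k|h$. Hence $\|Z_{s,t}\|_{H^{-1}}\lesssim R^{-1}+R^{d/2}h$ for all $R\ge1$, and so
$$
\|Z_{s,t}\|_{H^{-1}}\lesssim h^{2/(d+2)}\le h^{2/5}.
$$

The multiplier of $\mu_{s,t}$ is also bounded by $h$. Interpolate this with Assumption 1.1, giving the latter the weight $\vartheta:=\frac{d+2}{d+6}\le\frac59$. Since $\vartheta\rho>\frac d2+1$ and $1-\vartheta(1-\gamma)>\frac7{10}$,
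$$
|\mu_{s,t}f|_{a+1}\lesssim h^{7/10}\|f\|_{H^a}.
$$
The two quantities in (5.1) are therefore $O(h^{7/10})$ and $O(h^{11/10})$. Lemma 2.2 and (2.3) with $R=h^{-11/20}$ give $\|Z_{s,t}\|_{H^{-1}}\lesssim h^{11/20}$. Thus $[Z]<\infty$. ∎

For the next estimate, set
$$
\{f\}_a:=\sup_I\|f\|_{H^a}+|I|^\gamma\sup_{s<t}h^{-\gamma}\|f_{s,t}\|_{H^{a-1}}.
$$

**Lemma 5.2.** *Let $F$ and $G$ be weakly continuous in $L^2$, and let $\chi\in C(I;C^\infty)$. Then*
$$
\Big|\int_s^t\langle F,(\tau G)\cdot\nabla\chi\rangle\,\mathrm dt'\Big|\le C\lambda|I|^\gamma\{G\}_{-2}\{F\}_0\{\chi\}_2.
$$

*Proof.* By (2.1),
$$
|\langle F,V\cdot\nabla\chi\rangle|\le\min\big\{|V|_0\|F\|_{L^2}\|\chi\|_{H^1},\ |V|_1\|F\|_{H^{-1}}\|\chi\|_{H^2}\big\}.
$$
By (2.2),
$$
|\mu_{r,t}G_s|_1\le\lambda h^\gamma\|G_s\|_{H^{-2}},\qquad|\mu_{r,t}G_{s,r}|_0\le\lambda h^\gamma\|G_{s,r}\|_{H^{-3}}.
$$
Use the first trilinear bound for the germ and for the increments of $G$ and $\chi$. Use the second for the increment of $F$. Lemma 2.2 concludes. ∎

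### 5.2. Uniqueness

**Proposition 5.3.** *Let $Z$ and $\tilde Z$ be weak solutions bounded by $M$ in $L^2$ on $[0,T]$. Then*
$$
\sup_{[0,T]}\|Z-\tilde Z\|_{H^{-2}}\le C(M,T,\Lambda_T)\,\|Z_0-\tilde Z_0\|_{H^{-2}}.
$$

*Proof.* Let $I=[t_0,t_1]$ satisfy $\lambda M|I|^\gamma\le\varepsilon$, where $\varepsilon\le1$ is a small constant chosen below. By Lemma 5.1, $\{Z\}_0+\{\tilde Z\}_0\le CM$. Set
$$
Y:=Z-\tilde Z,\qquad D:=\sup_I\|Y\|_{H^{-2}}.
$$

*Step 1: Temporal regularity of the difference.* We have
$$
\partial_tY^+=-\mathbf P\operatorname{div}\big(\tau Z^-\otimes Y^++\tau Y^-\otimes\tilde Z^+\big),
$$
and symmetrically for $Y^-$. We apply Lemma 2.4 with $\|\cdot\|_{(i)}=\|\cdot\|_{H^{-2-i}}$. The seminorm $[Y]$ is finite by Lemma 5.1.

By (2.1) and (2.2), the germ is at most $C\lambda MDh^\gamma$ in $H^{-3}$. Its defect is bounded in $H^{-4}$ by a constant times
$$
|\mu_{r,t}Z_{s,r}|_2\,D+|\mu_{r,t}Z_s|_3\,\|Y_{s,r}\|_{H^{-3}}+|\mu_{r,t}Y_{s,r}|_0\,M+|\mu_{r,t}Y_s|_1\,\|\tilde Z_{s,r}\|_{H^{-1}}.
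$$
By (2.2) and Lemma 5.1, this is at most $C\lambda M([Y]+\lambda MD)h^{2\gamma}$. Hence $[Y]\le C\lambda MD$, and so $\{Y\}_{-2}\le CD$.

*Step 2: The dual equation.* Fix $t\in I$ and a smooth divergence-free $\chi^*$. Let $\chi^N$ be the smooth solution on $I$ of the linear problem
$$
\partial_{t'}\chi^N+\mathbf P\big((\tau^+\Pi_NZ^-)\cdot\nabla\chi^N\big)=0,\qquad\chi^N_t=\chi^*.
$$
Apply Proposition 3.1 with $m=2$ and $\kappa=1$. Then $\|\cdot\|_a=\|\cdot\|_{H^{a+2}}$ and $|\cdot|_{a,*}=|\cdot|_{a+1}$. By (2.2) and Lemma 5.1, (3.3) holds with $K=C\lambda M$, uniformly in $N$.

For small $\varepsilon$, part (ii) gives $\sup_I\mathcal E(\chi^N)\le2\mathcal E(\chi^*)$. Part (i) then gives
$$
\{\chi^N\}_2\le C\|\chi^*\|_{H^2}.
$$

*Step 3: Duality.* Weak solutions are Lipschitz in time with values in $H^{-3}$, so we may test the equations for $Z^+$ and $\tilde Z^+$ against $\chi^N$. Subtracting,
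$$
\begin{aligned}
\langle Y_t^+,\chi^*\rangle={}&\langle Y^+_{t_0},\chi^N_{t_0}\rangle+\int_{t_0}^t\big\langle Y^+,\big(\tau^+(1-\Pi_N)Z^-\big)\cdot\nabla\chi^N\big\rangle\,\mathrm dt'\\
&+\int_{t_0}^t\big\langle\tilde Z^+,(\tau^+Y^-)\cdot\nabla\chi^N\big\rangle\,\mathrm dt'.
\end{aligned}
$$
Since $\{(1-\Pi_N)Z^-\}_{-2}\le CMN^{-2}$, Lemma 5.2 shows that the first integral vanishes as $N\to\infty$. The second is at most $C\varepsilon D\|\chi^*\|_{H^2}$.

Take the supremum over $\chi^*$ and $t$, and argue likewise for $Y^-$. This gives
$$
D\le C\|Y_{t_0}\|_{H^{-2}}+C\varepsilon D.
$$
For small $\varepsilon$ the last term is absorbed. Finitely many such intervals cover $[0,T]$. ∎

### 5.3. Existence and temporal continuity

*Proof of Theorem 1.3.* Uniqueness follows from Proposition 5.3.

For existence, let $Z^N$ be the smooth solution with data $\Pi_NZ_0$. By Proposition 5.3, $Z^N$ converges in $C([0,T];H^{-2})$ to some $Z$. Lower semicontinuity gives
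$$
\|Z_t^\pm\|_{L^2}\le\|Z_0^\pm\|_{L^2}, \tag{5.2}
$$
and also (1.4) when the data lie in $H^m$.

To pass to the limit in Definition 1.5, split the drift with $\Pi_R$. The low-frequency part converges by weak convergence in $L^2$. By Lemmas 5.1 and 5.2, the high-frequency part contributes $O(R^{-2})$, uniformly in $N$. For the limit $Z$, that part tends to zero by dominated convergence. Hence $Z$ is a weak solution.

Next, $t\mapsto-Z_{t_1-t}$ solves (1.5) on $[0,t_1]$ for the reversed path, which satisfies the same bound as $w$. By uniqueness it is the solution just constructed from its own data, so it also obeys (5.2). Equality therefore holds in (5.2). This is conservation of energy and cross helicity.

Weak continuity and constancy of the norm imply $Z\in C([0,T];L^2)$. Finally, suppose that $Z_0^n\to Z_0$ in $L^2$ and $t_n\to t$. Proposition 5.3 gives $Z^n_{t_n}\rightharpoonup Z_t$, and the norms converge, so the convergence is strong. Thus $Z^n\to Z$ in $C([0,T];L^2)$. ∎

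## 6. Brownian guide fields

We now prove Theorem 1.4. Write $U=(u,b)$, $JU=(b,u)$, and
$$
\mathcal AU:=\Big(\big(\nu+\tfrac{\sigma^2}2\big)\Delta u,\ \big(\eta+\tfrac{\sigma^2}2\big)\Delta b\Big),
$$
$$
\mathcal B(U):=\big(\mathbf P(b\cdot\nabla b-u\cdot\nabla u),\ b\cdot\nabla u-u\cdot\nabla b\big).
$$
The Itô form of (1.3) is
$$
\mathrm dU=\big(\mathcal AU+\mathcal B(U)\big)\,\mathrm dt+\sigma\sum_i\partial_iJU\,\mathrm dW^i. \tag{6.1}
$$

### 6.1. Coercivity

In the usual inner product, the noise cancels the extra Laplacian in $\mathcal A$ exactly. A different inner product behaves better. Set
$$
\zeta:=\frac{\nu-\eta}{\nu+\eta+2\sigma^2}\in(-1,1),\qquad c_0:=\frac{2\nu\eta+\sigma^2(\nu+\eta)}{\nu+\eta+2\sigma^2}>0,
$$
$$
(U,\tilde U)_m:=(1-\zeta)\langle u,\tilde u\rangle_{H^m}+(1+\zeta)\langle b,\tilde b\rangle_{H^m}.
$$
Since $(1-\zeta)\nu-\zeta\sigma^2=(1+\zeta)\eta+\zeta\sigma^2=c_0$, integration by parts gives
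$$
2(\mathcal AU,U)_m+\sigma^2\sum_i(\partial_iJU,\partial_iJU)_m=-2c_0\|\nabla U\|_{H^m}^2. \tag{6.2}
$$

We also use a stochastic Gronwall inequality.

**Lemma 6.1.** *Let $X,D,F\ge0$ be adapted, with $X$ continuous. Let $G$ be continuous, adapted and non-decreasing, with $G_0=0$. Suppose that*
$$
\mathrm dX+D\,\mathrm dt\le X\,\mathrm dG+F\,\mathrm dt+\mathrm d\mathcal M
$$
*for a continuous local martingale $\mathcal M$. Then for $a,R,\varepsilon>0$,*
$$
\mathbb P\Big(\sup_{t\le T}\Big(X_t+\int_0^tD\Big)>a\Big)\le\frac{e^R\varepsilon}a+\mathbb P(G_T>R)+\mathbb P\Big(X_0+\int_0^TF>\varepsilon\Big).
$$

*Proof.* On $\{X_0\le\varepsilon\}$, stop when $X_0+\int_0^tF$ exceeds $\varepsilon$. The stopped process
$$
e^{-G_t}X_t+\int_0^te^{-G}D+\varepsilon-X_0-\int_0^tF
$$
is a non-negative local supermartingale starting from $\varepsilon$. Apply the maximal inequality. ∎

### 6.2. Existence and pathwise uniqueness

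*Proof of Theorem 1.4.* Let $U_N$ solve (6.1) with $\mathcal B$ replaced by $\Pi_N\mathcal B$ and with data $\Pi_NU^0$. Put $E:=\|U^0\|_{L^2}$.

*Step 1: The energy estimates.* In the usual inner product, the noise and the nonlinearity both drop out of Itô's formula. Almost surely,
$$
\|U_N(t)\|_{L^2}^2+2\int_0^t\big(\nu\|\nabla u_N\|_{L^2}^2+\eta\|\nabla b_N\|_{L^2}^2\big)\,\mathrm dt'\le E^2. \tag{6.3}
$$
In particular, $U_N$ is global.

In the weighted inner product, $(\mathcal B(U),U)_0=2\zeta\langle b\cdot\nabla u,b\rangle$. By Ladyzhenskaya's inequality, its modulus at $U_N$ is at most $CE\|\nabla u_N\|_{L^2}\|b_N\|_{H^1}$. Itô's formula and (6.2) give
$$
c_0\,\mathbb E\int_0^T\|\nabla U_N\|_{L^2}^2\,\mathrm dt\le E^2+CE\,\mathbb E\int_0^T\|\nabla u_N\|_{L^2}\|b_N\|_{H^1}\,\mathrm dt.
$$
Since $\nu+\eta>0$, (6.3) bounds one of the last two factors in $L^2(0,T)$ by a deterministic constant. Young's inequality absorbs the other. Using Ladyzhenskaya's inequality again,
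$$
\mathbb E\int_0^T\big(\|U_N\|_{H^1}^2+\|U_N\|_{L^4}^4\big)\,\mathrm dt\le C(E,T). \tag{6.4}
$$

*Step 2: Higher derivatives.* The Gagliardo–Nirenberg inequalities give
$$
\|U\otimes U\|_{H^m}\le C\|U\|_{L^4}\|U\|_{H^m}^{1/2}\|U\|_{H^{m+1}}^{1/2}. \tag{6.5}
$$
Also $|(\mathcal B(U),U)_m|\le C\|U\otimes U\|_{H^m}\|\nabla U\|_{H^m}$. By (6.2) and Young's inequality, Lemma 6.1 applies with
$$
X=(U_N,U_N)_m,\quad D=c_0\|\nabla U_N\|_{H^m}^2,\quad \mathrm dG=C\big(1+\|U_N\|_{L^4}^4\big)\,\mathrm dt,\quad F=0.
$$
If $U^0\in H^m$, then (6.4) shows that $U_N$ is bounded in probability in $C([0,T];H^m)\cap L^2(0,T;H^{m+1})$, uniformly in $N$.

*Step 3: Differences.* For $V=U-\tilde U$,
$$
2|(\mathcal B(U)-\mathcal B(\tilde U),V)_0|\le\tfrac{c_0}2\|\nabla V\|_{L^2}^2+C\big(1+\|U\|_{L^4}^4+\|\tilde U\|_{L^4}^4\big)\|V\|_{L^2}^2. \tag{6.6}
$$
For two pathwise solutions, use Itô's formula for the triple $H^1\subset L^2\subset H^{-1}$ [LR, Theorem 4.2.5], after localisation. Together with (6.2), (6.6) and Lemma 6.1, it gives pathwise uniqueness.

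Suppose next that $U^0\in H^1$, and let $V=U_N-U_{N'}$ with $N<N'$. The equation for $V$ contains the additional term $(\Pi_N-\Pi_{N'})\mathcal B(U_N)$. After Young's inequality, it contributes
$$
F=CN^{-2}\|U_N\otimes U_N\|_{H^1}^2.
$$
By (6.5) and Step 2, $\int_0^TF\to0$ in probability. Lemma 6.1 shows that $U_N$ is Cauchy in probability in $C([0,T];L^2)\cap L^2(0,T;H^1)$. This space embeds into $L^4_{t,x}$, so the limit solves (6.1). It inherits (6.3), (6.4) and the bounds of Step 2.

For $U^0\in L^2$, the solutions with data $\Pi_NU^0$ are Cauchy in the same sense, by (6.4) and (6.6). Their limit is the required solution.

*Step 4: Temporal continuity and smoothing.* If $U^0\in H^m$, then $\mathcal B(U)\in L^2(0,T;H^{m-1})$ by (6.5). The theorem just cited, for the triple $H^{m+1}\subset H^m\subset H^{m-1}$, gives continuous paths in $H^m$.

All of the above extends to random data measurable at the initial time, by localising on sets where the data are bounded. A solution with $H^m$ data lies almost surely in $H^{m+1}$ at almost every time. Restarting at such times and using uniqueness, induction gives $U\in C((0,\infty);H^m)$ almost surely, for every $m$. ∎
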